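\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathsf X}
\newcommand{\tX}{\widetilde{\mathsf X}}
\newcommand{\B}{\mathsf B}
\newcommand{\GX}{\Gamma\backslash\mathsf X}
\newcommand{\DX}{\mathbb D(\mathsf X)}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D_\Gamma}
\newcommand{\cHC}{c_{\mathrm{HC}}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}

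\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Joint resonances for Anosov quotients]{Joint resonances for locally symmetric spaces\\ of arbitrary rank:\\ the case of Borel Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

On a noncompact manifold the Laplacian often has few eigenvalues or none. Their place is taken by the resonances, the poles that appear when the resolvent, restricted to compactly supported functions, is continued through the continuous spectrum. One asks whether the continuation exists, where its poles lie, how many there are, and what their residues mean. For a Riemannian symmetric space $\X=G/K$ of the noncompact type and of rank one, the answers can be found in \cite{HP09}. In higher rank the continuation was begun in \cite{MV05,Str05}. Hilgert, Pasquale and Przebinda then computed the resonances and residue operators of most spaces of rank two \cite{HPP14,HPP15a,HPP15b}.

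The resonances of $\X$ depend only on its root data. Those of a quotient $\GX$ are spectral invariants of the discrete group $\Gamma$. For convex cocompact groups in rank one, the resolvent was continued in \cite{MM87,GZ95} for real hyperbolic spaces and in \cite{EMM91} for complex ones. Bunke and Olbrich \cite{BO00,BO12} treated all classical spaces, but had to exclude the Cayley plane; see also \cite{DH24}. The residues are related to invariant distributions on the limit set and to the geodesic flow \cite{BO00,GHW18}. For real hyperbolic spaces, the number of resonances is bounded in terms of the dimension of the limit set \cite{GLZ04,DD13}.

In higher rank the Laplacian is replaced by the algebra $\DX$ of invariant differential operators, the geodesic flow by the Weyl chamber flow, and convex cocompact groups by Anosov groups. For compact quotients, the correspondence between $\DX$ and the flow is proved in \cite{HWW23}; see \cite{Hi23} for a survey with open problems. For Anosov groups, Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW26} recently constructed the resonances of the flow and continued the zeta functions and Poincar\'e series. They point out that there is no theory of joint quantum resonances for $\DX$ on noncompact locally symmetric spaces of higher rank.

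This paper provides such a theory for every $\X$ and every subgroup $\Gamma\subset G$ that is Anosov with respect to a minimal parabolic subgroup. The object we continue is the \emph{joint resolvent} $R_\Gamma(\lambda)$, $\lambda\in\fa_\C^*$. When $\Re\lambda$ is sufficiently dominant, it is the bounded operator on $L^2(\GX)$ with kernel
\[
\frac1{\Pi(\lambda)\cHC(\lambda)}\sum_{\gamma\in\Gamma}\Phi_{-\lambda}\big(\kappa(x,\gamma y)\big).
\]
Here $\Phi$ is the Harish-Chandra series, $\kappa$ is the vector-valued distance, and $\Pi$ is the product of the indivisible positive roots. In rank one this is the resolvent of the Laplacian. On a product of rank-one spaces it is the product of the resolvents of the partial Laplacians. In general it is the kernel of Cauchy's formula for the functional calculus of $\DX$; see Remark~\ref{rem:resolvent}.

Let $r$ be the rank of $\X$ and $\Lambda$ the limit set of $\Gamma$ in the Furstenberg boundary. Let $\cH$ be the union of the hyperplanes \eqref{eq:H}, which do not depend on $\Gamma$. We prove the following.
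\begin{enumerate}
\item $R_\Gamma(\lambda):C_c^\infty(\GX)\to C^\infty(\GX)$ extends meromorphically to all of $\fa_\C^*$. Its poles outside $\cH$, which we call resonances, have residue operators of finite rank (Theorem~\ref{thm:ext}). The case $r=1$ includes the Cayley plane.
\item A point $\lambda\notin\cH$ is a resonance if and only if $\Lambda$ carries a nonzero $\Gamma$-conformal distribution with parameter $\lambda$. The Poisson transform identifies these distributions with the resonant states (Theorem~\ref{thm:qc}). This is the quantum-classical correspondence for the first band of the Weyl chamber flow.
\item The tube over the convergence domain of the Poincar\'e series contains no resonance. Every boundary point of that domain outside $\cH$ is a resonance (Theorem~\ref{thm:location}).
\item The resonances obey a fractal Weyl upper bound. Their $(2r-2)$-dimensional volume in a ball of fixed radius around $i\xi$, counted with multiplicity, is $O(|\xi|^{d})$ as $\xi\to\infty$ in $\fa^*$, for every $d$ larger than the upper box dimension of $\Lambda$ (Theorem~\ref{thm:weyl}).
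\end{enumerate}
We do not describe the singularities on $\cH$ when $r\geq2$, and we do not treat non-minimal parabolic subgroups. In higher rank our results concern $\DX$ as a whole, and not the resolvent of the single operator $\Delta$.

We work on Oshima's compactification of $\X$, where $\Gamma$ is expanding along $\Lambda$ in all directions. The use of expanding covers of the limit set goes back to Sullivan \cite{Su85}; see \cite{KLP17} for Anosov groups. Such a cover gives a transfer operator of the kind studied by Ruelle \cite{Ru90}, and this operator continues Poincar\'e series with arbitrary smooth amplitudes. The continuation of Poincar\'e series in \cite{GLW26}, obtained there by microlocal methods, is the closest precedent for this step. The main difficulty is to show that \emph{every} conformal distribution produces a pole of $R_\Gamma$. For this we write its Poisson transform as a telescoping sum over $\Gamma$. The counting argument follows the strategy of \cite{GLZ04}, with jets along $\Lambda$ in place of holomorphic functions.

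\section{Preliminaries}

\subsection{General notation}
A family of continuous linear maps is called holomorphic if its value on each vector is holomorphic. It is called meromorphic if it becomes holomorphic, locally, after multiplication by a nonzero scalar holomorphic function. For meromorphic functions of one variable $\eps$, the symbol $\Res$ denotes the residue at $\eps=0$, and $f\equiv g$ means that $f-g$ is holomorphic at $\eps=0$. The coefficients of the negative powers of $\eps$ are the \emph{polar coefficients}.

\subsection{Symmetric spaces and Oshima's compactification}
Let $G$ be a connected noncompact real semisimple Lie group with finite center, and let $G=KAN$ be an Iwasawa decomposition. Put $\X=G/K$ and $o=eK$. Let $P=MAN$ be the minimal parabolic subgroup, $\overline N$ the opposite of $N$, and $\B=G/P=K/M$. We denote the positive restricted roots by $\Sigma^+\subset\fa^*$, the indivisible ones by $\Sigma_0^+$, and the simple ones by $\alpha_1,\dots,\alpha_r$. The multiplicities are $m_\alpha$, and $\rho=\frac12\sum_{\alpha\in\Sigma^+}m_\alpha\alpha$. The open positive chambers are $\fa^+$ and $\fa^*_+$. Let $W$ be the Weyl group and $w_0$ its longest element. Set
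\[
\lambda_\alpha=\inner\lambda\alpha/\inner\alpha\alpha,\qquad \lambda^*=-w_0\lambda,\qquad H^*=-w_0H .
\]
Two points of $\B$ are \emph{antipodal} if they form a pair in the $G$-orbit of $(eP,w_0P)$.

The vector-valued distance is defined by $\kappa(go,g\exp(H)o)=H$ for $H\in\overline{\fa^+}$. We write $\kappa(y)=\kappa(o,y)$. Then $\kappa(y,x)=\kappa(x,y)^*$ and $|\kappa(x)-\kappa(y)|\leq d(x,y)$. Define $\beta:\X\times\B\to\fa$ and the Poisson kernel $p_\lambda(x)\in C^\infty(\B)$ by
\[
\beta(kn\exp(H)o,kM)=H,\qquad p_\lambda(x)(b)=e^{(\lambda+\rho)\beta(x,b)}.
\]
For $D\in\DX$ one has $Dp_\lambda=\widehat D(\lambda)p_\lambda$. The map $D\mapsto\widehat D$ is an isomorphism onto the $W$-invariant polynomials. For the positive Laplacian, $\widehat\Delta(\lambda)=\inner\rho\rho-\inner\lambda\lambda$.

Oshima \cite{Os78} constructed a compact real analytic $G$-manifold $\tX$ without boundary, which contains $\X$ as an open orbit and $\B$ as a closed orbit. It has a chart $\overline N\times\R^r$ with the following properties. The point $\bar n\exp(H)o$ has coordinates $(\bar n,t)$ with $t_j=e^{-\alpha_j(H)}$, and $\bar nP$ has coordinates $(\bar n,0)$. An element $m\exp(H)\in MA$ acts by conjugating $\bar n$ and multiplying $t_j$ by $e^{-\alpha_j(H)}$. Two points of the chart lie in the same $G$-orbit exactly when their coordinates $t_j$ have the same signs in $\{-,0,+\}$. We fix a Riemannian metric on $\tX$. Neighborhoods of subsets of $\B$ are taken in $\tX$ unless the context says otherwise.

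By the inverse function theorem, $(kM,z)\mapsto k\cdot(e,z)$ identifies $\B\times(-c,c)^r$, for small $c$, with a neighborhood $\mathsf U$ of $\B$. In these coordinates $\mathsf U\cap\X=\{z_1,\dots,z_r>0\}$, and there $z_j=e^{-\alpha_j(\kappa)}$. The functions $z_j$, $z_j\circ g$ and $t_j$ are defining functions of the same hypersurface and have the same sign. Their quotients are therefore analytic and positive. This has three consequences.

First, in the chart,
\begin{equation}\label{eq:kappaH}
\kappa(\bar n\exp(H)o)-H\quad\text{extends analytically near }\overline N\times\{0\}.
\end{equation}
Second, $\beta(\bar n\exp(H)o,w_0P)=-H^*$. By \eqref{eq:kappaH} and $K$-invariance,
\begin{equation}\label{eq:beta}
\beta(x,b)+\kappa(x)^*\quad\text{extends analytically near the antipodal pairs in }\tX\times\B .
\end{equation}
Third, $\sigma(g,y)=\kappa(gy)-\kappa(y)$ extends analytically to $\{(g,y):y,gy\in\mathsf U\}$. On $G\times\B$ it is a cocycle which vanishes on $K$ and satisfies $\sigma(\exp H,eP)=H$. Hence it is the Iwasawa cocycle, that is,
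\begin{equation}\label{eq:cocycle}
\beta(gx,gb)=\beta(x,b)+\sigma(g,b).
\end{equation}
For a function $F$ on $\B$, or on a neighborhood of $\B$, put
\[
(F|_\lambda g)(y)=e^{-(\lambda+\rho)\sigma(g,y)}F(gy).
\]
Then $p_\lambda(go)=1|_\lambda g^{-1}$ and $p_\lambda(gx)|_\lambda g=p_\lambda(x)$.

\begin{lem}\label{lem:contract}
Let $g_n\in G$ satisfy $g_no\to b^+\in\B$ and $g_n^{-1}o\to b^-\in\B$. Let $y_n\to y$ in $\tX$, where either $y\in\X$, or $y\in\B$ is antipodal to $b^-$. Then $g_ny_n\to b^+$ and $\|dg_n(y_n)\|\to0$. If all $y_n$ lie in $\B$, then $\sigma(g_n,y_n)-\kappa(g_no)$ is bounded.
\end{lem}
\begin{proof}
Write $g_n=k_n\exp(H_n)k_n'$ with $H_n=\kappa(g_no)$. Then $\alpha_j(H_n)\to\infty$ for all $j$. It suffices to consider subsequences along which $k_n\to k$ and $k_n'\to k'$. Then $b^+=kP$ and $k'b^-=w_0P$. The points antipodal to $w_0P$ form $\overline NP/P$, so $k'y$ lies in the chart. In exponential coordinates on $\overline N$, the elements $\exp(H_n)$ act on the chart by linear maps tending to $0$. This gives the first two claims. The last one follows from \eqref{eq:kappaH}.
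\end{proof}

\begin{lem}\label{lem:indicial}
For $D\in\DX$, the operator $D^\lambda=e^{(\lambda+\rho)\kappa}De^{-(\lambda+\rho)\kappa}$ extends to a differential operator with analytic coefficients near $\B$, depending polynomially on $\lambda$. For every smooth $F$ one has $D^\lambda F=\widehat D(-\lambda)F$ on $\B$.
\end{lem}
\begin{proof}
By $K$-invariance we may work in the chart. As a left invariant operator on $\overline NA\cong\X$, the operator $D$ is a polynomial in the vector fields $t_j\partial_{t_j}$ and $t^\alpha Y$. Here $Y\in\mathfrak g_{-\alpha}$ is left invariant on $\overline N$, and $t^\alpha=e^{-\alpha(H)}$ is a monomial in $t$. Each such field $V$ vanishes on $\B$, and $VH$ is constant. Conjugation turns $V$ into
\[
V-(\lambda+\rho)\big(VH+V(\kappa-H)\big).
\]
By \eqref{eq:kappaH}, this operator is analytic, and on $\B$ it is multiplication by $-(\lambda+\rho)(VH)$. So on $\B$ the operator $D^\lambda$ is multiplication by the eigenvalue of $D$ on $e^{-(\lambda+\rho)(H)}=p_{\lambda^*}(\cdot)(w_0P)$. That eigenvalue is $\widehat D(\lambda^*)=\widehat D(-\lambda)$.
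\end{proof}

\subsection{Anosov subgroups and conformal distributions}
Throughout the paper, $\Gamma\subset G$ is an infinite \emph{Borel Anosov} subgroup. This means that $\Gamma$ is finitely generated and that, for some $c,c'>0$,
\[
\alpha_j(\kappa(\gamma o))\geq c|\gamma|-c'\qquad(\gamma\in\Gamma,\ 1\leq j\leq r),
\]
where $|\gamma|$ is the word length. Examples are convex cocompact groups in rank one, Hitchin surface groups, and Schottky groups generated by high powers of loxodromic elements in general position.

We use the following theorem \cite{GGKW17,KLP17,KLP18,BPS19}. \emph{The group $\Gamma$ is word hyperbolic. The map $\gamma\mapsto\gamma o$ extends to a continuous equivariant map $\Gamma\cup\partial\Gamma\to\X\cup\B$, which sends distinct points of $\partial\Gamma$ to antipodal points of $\B$.} Convergence of $k_n\exp(H_n)o$ to $b\in\B$ means here that $k_nM\to b$ and $\alpha_j(H_n)\to\infty$ for all $j$, which is convergence in $\tX$. We identify $\partial\Gamma$ with its image, the \emph{limit set} $\Lambda$.

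Let $\mathcal E\subset\Gamma\times\Lambda$ be the set of pairs joined by a geodesic ray that passes through $e$. Their Gromov products at $e$ are bounded, so $\mathcal E$ does not accumulate on the diagonal of $\Lambda\times\Lambda$.

\begin{lem}\label{lem:anosov}
\textup{(a)} If $C\subset\X$ is compact and $V$ is a neighborhood of $\Lambda$, then $\gamma C\subset V$ for all but finitely many $\gamma\in\Gamma$.

\textup{(b)} If $(\gamma_n)$ is a geodesic ray from $e$ to $b\in\Lambda$, then $\|d\gamma_n(\gamma_n^{-1}b)\|\to0$ and $\alpha_j(\sigma(\gamma_n,\gamma_n^{-1}b))\to\infty$ for all $j$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:contract} along convergent subsequences. For (b), note that $(\gamma_n^{-1},\gamma_n^{-1}b)\in\mathcal E$.
\end{proof}

Let $\cD$ be the interior of the set of $\eta\in\fa^*$ such that $\sum_\gamma e^{-(\eta+\rho)\kappa(\gamma o)}<\infty$. It is convex and stable under $*$. It contains $\eta+s\nu$ for all $\eta\in\fa^*$, $\nu\in\fa_+^*$ and large $s$, and it does not contain $-\rho$.

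We denote by $\cC_\lambda$ the space of distributions $T\in C^\infty(\B)'$ such that
\[
\supp T\subset\Lambda,\qquad T(\phi|_\lambda\gamma)=T(\phi)\quad(\phi\in C^\infty(\B),\ \gamma\in\Gamma).
\]
These are the \emph{conformal distributions} on $\Lambda$. The positive ones are the Patterson--Sullivan measures. The Poisson transform of a distribution $T$ on $\B$ is $\cP_\lambda T(x)=T(p_\lambda(x))$. For $T\in\cC_\lambda$ it is a $\Gamma$-invariant joint eigenfunction of $\DX$.

Functions on $\GX$ are viewed as $\Gamma$-invariant functions on $\X$. With a partition of unity we write each $f\in C_c^\infty(\GX)$ as $f=\sum_\gamma f_0\circ\gamma$, where $f_0\in C_c^\infty(\X)$. For invariant $u$ we put $\inner fu=\int_\X f_0u\,dx$. This does not depend on the choice of $f_0$.

\subsection{The joint resolvent of $\DX$}
Set
\begin{equation}\label{eq:H}
\cH=\{\lambda\in\fa_\C^*:\ 2\lambda_\alpha\in\Z_{<0}\text{ for some }\alpha\in\Sigma_0^+\}.
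\end{equation}
Let $\cHC$ be Harish-Chandra's $c$-function, $\Pi(\lambda)=\prod_{\alpha\in\Sigma_0^+}\lambda_\alpha$, and $\mathbf c=\Pi\,\cHC$. We need three classical facts.

\begin{itemize}
\item[(F1)] The function $\mathbf c$ is holomorphic and nonzero outside $\cH$. This follows from the Gindikin--Karpelevich formula \cite[Ch.~IV, Theorem 6.14]{He2}.
\item[(F2)] The transform $\cP_\lambda$ is injective on $C^\infty(\B)'$ for $\lambda\notin\cH$. Indeed, it is injective unless $\lambda$ is a pole of the denominator of that formula \cite[Ch.~III, Theorem 6.1]{He3}.
\item[(F3)] The Harish-Chandra series has the form
\[
\Phi_{-\lambda}(H)=e^{-(\lambda+\rho)(H)}\,\Psi_\lambda\big(e^{-\alpha_1(H)},\dots,e^{-\alpha_r(H)}\big)\qquad(H\in\fa^+).
\]
Here $\Psi_\lambda$ is holomorphic on the unit polydisc and $\Psi_\lambda(0)=1$. It is meromorphic in $\lambda$, with at most simple poles along hyperplanes of $\cH$. On $\kappa^{-1}(\fa^+)$ one has $D(\Phi_{-\lambda}\circ\kappa)=\widehat D(-\lambda)\,\Phi_{-\lambda}\circ\kappa$. See \cite[Ch.~IV, \S5]{He2} and \cite[Part I, \S4.2]{HS94}.
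\end{itemize}

Define, for almost all $(x,y)$,
\[
r_\lambda(x,y)=\mathbf c(\lambda)^{-1}\,\Phi_{-\lambda}(\kappa(x,y)).
\]
Then $r_\lambda(x,y)=r_{\lambda^*}(y,x)$. This kernel is singular where $\kappa(x,y)$ lies on a wall. The next lemma shows that the singularity is integrable. Let $\delta=\prod_{\alpha\in\Sigma^+}\sinh^{m_\alpha}\alpha$ be the volume density in polar coordinates.

\begin{lem}\label{lem:L1}
Locally uniformly in $\lambda\notin\cH$,
\[
\delta(H)\,|\Phi_{-\lambda}(H)|\leq Ce^{(\rho-\Re\lambda)(H)}\qquad(H\in\fa^+).
\]
The same holds near a point of $\cH$, after multiplication by a polynomial that removes the poles of $\Psi_\lambda$.
\end{lem}
\begin{proof}
We adapt the monotonicity argument of \cite[\S6]{Op95}. The Cherednik operators
\[
T_\xi=\partial_\xi+\tfrac12\sum_{\alpha\in\Sigma^+}m_\alpha\,\alpha(\xi)\,(1+\coth\alpha)(1-s_\alpha)-\rho(\xi)\qquad(\xi\in\fa)
\]
commute, and $\widehat D(T)$ acts on $W$-invariant functions as the radial part of $D$ \cite[\S2]{Op95}. Extend $\Phi_{-\lambda}$ to a $W$-invariant function $u$ on $W\fa^+$. Let $q_1=1,q_2,\dots,q_{|W|}$ be a basis of the symmetric algebra of $\fa$ over its $W$-invariants. The vector $U=(q_j(T)u)_j$ then satisfies $T_\xi U=B(\xi,\lambda)U$, with a matrix $B$ that is polynomial in $\lambda$.

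Fix $\xi\in\fa^+$. For $H\in\fa^+$ put $U_w(H)=U(wH)$ and $\mathbf U=(U_w)_{w\in W}$. The equation for $T_{w\xi}U$ at the point $wH$ reads
\[
\partial_\xi U_w=-\tfrac12\sum_{\alpha\in\Sigma^+}m_\alpha\,\alpha(\xi)\coth\alpha\cdot(U_w-U_{ws_\alpha})+O(|\mathbf U|).
\]
Hence $|\partial_\xi\mathbf U|\leq(\partial_\xi\log\delta+C)|\mathbf U|$ in the Euclidean norm. So $s\mapsto e^{Cs}(\delta|\mathbf U|)(H+s\xi)$ is nondecreasing, and
\[
\delta(H)|\mathbf U(H)|\leq e^C\delta(H+\xi)|\mathbf U(H+\xi)|.
\]
On $\xi+\fa^+$ the entries of $\mathbf U$ are combinations of derivatives of $\Phi_{-\lambda}$ with bounded coefficients. By (F3), the right-hand side is $O(e^{(\rho-\Re\lambda)(H)})$.
\end{proof}

Thus $R(\lambda)f_0(x)=\int_\X r_\lambda(x,y)f_0(y)\,dy$ defines a meromorphic family of convolution operators $C_c^\infty(\X)\to C^\infty(\X)$, holomorphic outside $\cH$. If $\Re\lambda\in\rho+\fa_+^*$, then $r_\lambda(o,\cdot)\in L^1(\X)$. Convolution by it is then a bounded operator $R_\Gamma(\lambda)$ on $L^2(\GX)$, which we call the \emph{joint resolvent}. For $f,g\in C_c^\infty(\GX)$,
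\begin{equation}\label{eq:RGamma}
R_\Gamma(\lambda)f=\sum_{\gamma\in\Gamma}(R(\lambda)f_0)\circ\gamma,\qquad
\inner{f}{R_\Gamma(\lambda)g}=\inner{g}{R_\Gamma(\lambda^*)f}.
\end{equation}

\begin{rem}\label{rem:resolvent}
In rank one, $r_\lambda$ is a constant multiple of the Green function of $\Delta-\widehat\Delta(\lambda)$ \cite{MW92}. So $R_\Gamma(\lambda)$ is a constant multiple of $(\Delta-\widehat\Delta(\lambda))^{-1}$. If $\X$ is a product of rank-one spaces with Laplacians $\Delta_j$, then $r_\lambda$ factors, and $R_\Gamma(\lambda)$ is a constant multiple of $\prod_j(\Delta_j-\widehat\Delta_j(\lambda))^{-1}$.

In general, the name is justified by two classical identities \cite[Ch.~IV, \S\S5 and 7]{He2}. Let $\varphi_\lambda$ be the spherical function, and let $\kappa(y)\in\fa^+$. The first identity is Stone's formula
\[
\Pi(\lambda)\sum_{w\in W}\det(w)\,r_{w\lambda}(o,y)=\frac{\varphi_{-\lambda}(y)}{\cHC(\lambda)\cHC(-\lambda)}.
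\]
Its right-hand side is the joint spectral density, from which \cite{HPP15b} computes the resolvent of $\Delta$. The second is Cauchy's formula. If $k\in C_c^\infty(\X)$ is $K$-invariant and $h(\lambda)=\int k\varphi_\lambda$, then
\[
k(y)=\mathrm{const}\int_{\eta+i\fa^*}h(\lambda)\,r_\lambda(o,y)\,\Pi(\lambda)\,d\lambda\qquad(\eta\in\overline{\fa_+^*}).
\]
Up to a constant, $\Pi(\lambda)\,d\lambda=d\widehat D_1\wedge\dots\wedge d\widehat D_r$ for generators $D_1,\dots,D_r$ of $\DX$. We shall not use these two identities.
\end{rem}

\section{Meromorphic extension}

\subsection{Outgoing functions}
Shrinking $\mathsf U$, we fix a smooth map $\tilde\kappa:\X\to\fa$ that equals $\kappa$ on $\mathsf U\cap\X$. We call $u\in C^\infty(\X)$ \emph{$\lambda$-outgoing} if there are $F\in C^\infty(\tX)$ and a neighborhood $V\subset\mathsf U$ of $\Lambda$ such that
\[
u=e^{-(\lambda+\rho)\kappa}F\quad\text{on }V\cap\X .
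\]
We call $F$ an \emph{amplitude} and $F|_\B$ a \emph{boundary value} of $u$. A family $u_\lambda$ of $\lambda$-outgoing functions is a \emph{holomorphic outgoing family} if $u_\lambda\in C^\infty(\X)$ and $F_\lambda\in C^\infty(\tX)$ are holomorphic and $V$ is fixed. The parameter $\lambda$ may range over an open subset of $\fa_\C^*$ or of a complex line.

Every $\lambda_0$-outgoing $u$ belongs to the entire outgoing family $e^{-(\lambda-\lambda_0)\tilde\kappa}u$. We shall also use the following \emph{division property}. If a holomorphic outgoing family $u_\eps$ along a line $\lambda_0+\eps\nu$ has $u_0=0$, then $u_\eps/\eps$ is again such a family. An amplitude is $(F_\eps-F_0)/\eps$.

\begin{lem}\label{lem:outgoing}
\textup{(a)} If $u_\lambda$ is a holomorphic outgoing family, so are $u_\lambda\circ\gamma$ for $\gamma\in\Gamma$ and $Du_\lambda$ for $D\in\DX$. Near $\Lambda$, their amplitudes are $F_\lambda|_\lambda\gamma$ and $D^\lambda F_\lambda$.

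\textup{(b)} For $f_0\in C_c^\infty(\X)$, the functions $u_\lambda=R(\lambda^*)f_0$, $\lambda\notin\cH$, form a holomorphic outgoing family with boundary value
\begin{equation}\label{eq:bv}
\phi_{f_0,\lambda}=\mathbf c(\lambda)^{-1}\int_\X f_0(x)\,p_\lambda(x)\,dx .
\end{equation}
They satisfy $Du_\lambda=\widehat D(-\lambda)u_\lambda$ on a fixed neighborhood of $\B$. Near a point of $\cH$, the family becomes holomorphic after multiplication by a nonzero polynomial that does not depend on $f_0$.
\end{lem}
\begin{proof}
Part (a) follows from the definition of $\sigma$ and from Lemma~\ref{lem:indicial}. For (b), write $u_\lambda(y)=\int f_0(x)r_\lambda(x,y)\,dx$. Let $x=go$ with $g$ in a compact set, and let $y\in\X$ be close to $\B$. By (F3),
\[
\mathbf c(\lambda)\,r_\lambda(x,y)=\Phi_{-\lambda}(\kappa(g^{-1}y))=e^{-(\lambda+\rho)\kappa(y)}\big(\Psi_\lambda(z)|_\lambda g^{-1}\big)(y).
\]
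This is a joint eigenfunction in $y$. The last factor is smooth across $\B$, and on $\B$ it equals $1|_\lambda g^{-1}=p_\lambda(x)$. Now integrate against $f_0$.
\end{proof}

\subsection{A transfer operator}
By Lemma~\ref{lem:anosov}(b) and the compactness of $\Lambda$, there are finitely many $\gamma_i\in\Gamma$ and nonnegative $\chi_i\in C_c^\infty(\mathsf U\cap\gamma_i\mathsf U)$ such that $\sum_i\chi_i=1$ near $\Lambda$ and
\begin{equation}\label{eq:cover}
\|d\gamma_i(y)\|\leq\tfrac12,\qquad\sigma(\gamma_i,y)\in\fa^+\qquad\text{for }y\in\supp(\chi_i\circ\gamma_i).
\end{equation}
Define
\[
\cL_\lambda F=\sum_i(\chi_iF)|_\lambda\gamma_i=\sum_ia_{i,\lambda}\cdot(F\circ\gamma_i),\qquad a_{i,\lambda}=\chi_i|_\lambda\gamma_i\in C^\infty(\tX).
\]
This is an entire family of bounded operators on each $C^k(\tX)$. Put $\Theta(\lambda)=\sum_i\sup|a_{i,\lambda}|$. This number depends only on $\Re\lambda$. By \eqref{eq:cover}, $\Theta(\lambda+s\nu)\to0$ as $s\to+\infty$, for every $\nu\in\fa_+^*$.

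Let $|F|_j$ be the supremum over $\tX$ of the norm of the $j$-linear form $\nabla^jF$. In $\nabla^j(a_{i,\lambda}\cdot F\circ\gamma_i)$, the only term with $j$ derivatives of $F$ is $a_{i,\lambda}\nabla^jF(d\gamma_i\,\cdot,\dots,d\gamma_i\,\cdot)$. A term with $l$ derivatives of $F$ has at most $j-l$ derivatives of $a_{i,\lambda}$. Hence
\begin{equation}\label{eq:LY}
|\cL_\lambda F|_j\leq2^{-j}\Theta(\lambda)|F|_j+C\sum_{l<j}(1+|\lambda|)^{j-l}|F|_l ,
\end{equation}
where $C$ depends only on $j$ and on a bound for $|\Re\lambda|$.

\begin{pro}\label{pro:fredholm}
Let $Z$ be the set of $\lambda$ for which $1-\cL_\lambda$ is not injective on $C^\infty(\tX)$. It is an analytic subset of $\fa_\C^*$, and it meets each line $\lambda_0+\C\nu$, $\nu\in\fa_+^*$, in a discrete set.

Suppose $k\geq1$ and $2^{-k}\Theta(\lambda_0)<1$. Then there are finitely many $\psi_i\in C^\infty(\tX)$ and $\ell_i\in C^k(\tX)'$, and a neighborhood of $\lambda_0$, on which
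\[
\cG_\lambda=\Big(1-\cL_\lambda+\sum_i\psi_i\otimes\ell_i\Big)^{-1}
\]
exists and is holomorphic on every $C^{k'}(\tX)$, $k'\geq k$. In this neighborhood and outside $Z$,
\begin{equation}\label{eq:inverse}
(1-\cL_\lambda)^{-1}=\cG_\lambda+\sum_{i,j}n_{ij}(\lambda)\,(\cG_\lambda\psi_i)\otimes(\ell_j\cG_\lambda),
\end{equation}
where $(n_{ij}(\lambda))$ is the inverse of the matrix $1-(\ell_i\cG_\lambda\psi_j)$.
\end{pro}
\begin{proof}
Let $2^{-k}\Theta(\lambda)<1$. By \eqref{eq:LY},
\[
\|F\|_{C^k}\leq C\big(\|(1-s\cL_\lambda)F\|_{C^k}+\|F\|_{C^{k-1}}\big)\qquad(0\leq s\leq1).
\]
The inclusion $C^k\subset C^{k-1}$ is compact, so $1-s\cL_\lambda$ has closed range and finite dimensional kernel. By the homotopy invariance of the index, $1-\cL_\lambda$ is Fredholm of index $0$ on $C^k$. The same holds on every $C^{k'}$ with $k'\geq k$.

Some perturbation of $1-\cL_{\lambda_0}$ by an operator $\sum\psi_i\otimes\ell_i$ is therefore invertible on $C^k$. By density we may take the $\psi_i$ smooth. The perturbed operator stays invertible on $C^k$ for $\lambda$ near $\lambda_0$. It is then injective of index $0$ on every $C^{k'}$, hence invertible there.

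Formula \eqref{eq:inverse} is now checked by multiplication. Moreover, $Z$ is locally the zero set of $\det(1-(\ell_i\cG_\lambda\psi_j))$. Finally, $\lambda\notin Z$ whenever $\Theta(\lambda)<1$, so $Z$ contains none of the lines in question.
\end{proof}

\subsection{Meromorphic extension of the joint resolvent}
For $\Re\lambda\in\cD$ and $F\in C^0(\tX)$, the Poincar\'e series
\[
S_\lambda F=\sum_{\gamma\in\Gamma}\big(e^{-(\lambda+\rho)\tilde\kappa}F\big)\circ\gamma
\]
converges locally uniformly in $\lambda$ and on $\X$. If $F$ vanishes near $\Lambda$, the sum is locally finite by Lemma~\ref{lem:anosov}(a), and it is entire in $\lambda$. In particular,
\[
S^0_\lambda F=S_\lambda\big((1-\textstyle\sum_i\chi_i)F\big)
\]
is an entire family of maps $C^k(\tX)\to C^k(\GX)$, for every $k$. On $\X$ we have
\[
e^{-(\lambda+\rho)\tilde\kappa}\cdot(\chi_iF)|_\lambda\gamma_i=\big(e^{-(\lambda+\rho)\tilde\kappa}\chi_iF\big)\circ\gamma_i .
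\]
Summing over $i$ and over $\Gamma$ gives
\begin{equation}\label{eq:renewal}
S_\lambda(1-\cL_\lambda)=S_\lambda^0 .
\end{equation}
Hence $S_\lambda=S_\lambda^0(1-\cL_\lambda)^{-1}$ extends to $\fa_\C^*$ as a meromorphic family of maps $C^\infty(\tX)\to C^\infty(\GX)$. For $\lambda\notin Z$ and a $\lambda$-outgoing function $u$ with amplitude $F$, we define the \emph{regularized periodization}
\begin{equation}\label{eq:Per}
\Per_\lambda u=S_\lambda F+\sum_{\gamma\in\Gamma}\big(u-e^{-(\lambda+\rho)\tilde\kappa}F\big)\circ\gamma .
\end{equation}
The second sum is locally finite, and it is holomorphic along holomorphic outgoing families.

\begin{pro}\label{pro:Per}
\textup{(a)} $\Per_\lambda u$ does not depend on the choice of $F$. It equals $\sum_\gamma u\circ\gamma$ if $\Re\lambda\in\cD$ or if $u$ vanishes near $\Lambda$.

\textup{(b)} $\Per_\lambda(u\circ\gamma)=\Per_\lambda u$ for $\gamma\in\Gamma$, and $\Per_\lambda Du=D\Per_\lambda u$ for $D\in\DX$.

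\textup{(c)} Let $\nu\in\fa_+^*$, $k\geq1$ and $2^{-k}\Theta(\lambda_0)<1$. The polar coefficients of $\eps\mapsto S_{\lambda_0+\eps\nu}$ are operators of finite rank on $C^k(\tX)$. They annihilate the space $I_\Lambda$ of $C^k$ functions whose derivatives of order $\leq k$ vanish on $\Lambda$.
\end{pro}
\begin{proof}
Parts (a) and (b) are clear for $\Re\lambda\in\cD$. In general, embed $u$ in an entire outgoing family with constant amplitude. By Lemma~\ref{lem:outgoing}(a), the identities then follow by analytic continuation.

In (c), the finiteness of the rank follows from \eqref{eq:inverse}. A polar coefficient, followed by evaluation at a point of $\X$, is a distribution of order $\leq k$ on $\tX$. It is supported in $\Lambda$, because $S_\lambda F$ is entire when $F$ vanishes near $\Lambda$. Such a distribution annihilates $I_\Lambda$ \cite[Theorem 2.3.3]{Ho}.
\end{proof}

\begin{thm}\label{thm:ext}
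The joint resolvent $R_\Gamma(\lambda):C_c^\infty(\GX)\to C^\infty(\GX)$ extends meromorphically to $\fa_\C^*$, and it is holomorphic outside $\cH\cup Z^*$. For $\lambda_0\notin\cH$ and $\nu\in\fa_+^*$, the space
\[
\cV(\lambda_0,\nu)=\operatorname{span}\big\{\Res\big(\eps^jR_\Gamma(\lambda_0+\eps\nu)f\big):\ j\geq0,\ f\in C_c^\infty(\GX)\big\}
\]
is finite dimensional.
\end{thm}
\begin{proof}
By \eqref{eq:RGamma} and Lemma~\ref{lem:outgoing}(b), the extension is
\begin{equation}\label{eq:ext}
R_\Gamma(\lambda^*)f=\Per_\lambda\big(R(\lambda^*)f_0\big).
\end{equation}
The local denominators come from Lemma~\ref{lem:outgoing}(b) and from \eqref{eq:inverse}, so they do not depend on $f$. By \eqref{eq:Per}, the space $\cV(\lambda_0,\nu)$ lies in the sum of the ranges of the polar coefficients of $S_{\lambda_0^*+\eps\nu^*}$.
\end{proof}

A point $\lambda_0\notin\cH$ at which $R_\Gamma$ is not holomorphic is called a \emph{resonance}. Being a polar set, the set $\mathcal R_\Gamma$ of resonances is empty or a complex hypersurface in $\fa_\C^*\setminus\cH$. The \emph{multiplicity} of a resonance is $\mult(\lambda_0)=\min_{\nu\in\fa_+^*}\dim\cV(\lambda_0,\nu)$.

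\begin{cor}\label{cor:rankone}
\textup{(a)} Let $\X$ be any space of rank one and let $\Gamma$ be convex cocompact. Then $(\Delta-\widehat\Delta(\lambda))^{-1}:C_c^\infty(\GX)\to C^\infty(\GX)$ extends meromorphically to $\fa_\C^*\cong\C$, and all its polar coefficients have finite rank.

\textup{(b)} In any rank, let $b\in\B$ be antipodal to every point of $\Lambda$. Then the Eisenstein series $\sum_\gamma p_\lambda(\gamma x)(b)$ extends meromorphically to $\fa_\C^*$.
\end{cor}
\begin{proof}
(a) The proof of Theorem~\ref{thm:ext} applies at every point where $R(\lambda)$ is holomorphic, by the division property. The poles of $R(\lambda)$ are simple, with residues of finite rank \cite[Theorem 3.8]{HP09}. Near such a pole, the division property gives $R(\lambda)f_0=\eps^{-1}e^{-\eps\nu\tilde\kappa}u+u'_\eps$. Here $u$ lies in a fixed finite dimensional space of outgoing functions, and $u'_\eps$ is a holomorphic outgoing family. Now apply $\Per_\lambda$ and Proposition~\ref{pro:Per}(c).

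(b) By \eqref{eq:beta}, the functions $p_{\lambda^*}(\cdot)(b)$ form an entire outgoing family.
\end{proof}

\section{The residue operators}

\subsection{Reduction to boundary values}\label{ss:bv}
Fix $\lambda_0\notin\cH$ and $\nu\in\fa_+^*$, and write $\lambda=\lambda_0+\eps\nu$. The polar coefficients of $S_\lambda$ involve derivatives of the amplitude normal to $\B$. We remove these with an invariant differential operator. This is a separation of characteristic exponents, as in the theory of boundary values \cite{KO77}.

\begin{lem}\label{lem:q}
There is a holomorphic family $q_\eps\in\DX$ of bounded order, with $\widehat q_\eps(-\lambda)=1$, which has the following property. If $u_\eps$ is a holomorphic outgoing family whose boundary values vanish on a fixed neighborhood of $\Lambda$ in $\B$, then $q_\eps\Per_\lambda u_\eps\equiv0$.
\end{lem}
\begin{proof}
For $\mu=\sum\mu_j\alpha_j$ with $\mu_j\in\Z_{\geq0}$, put $|\mu|=\sum\mu_j$ and $z^\mu=\prod z_j^{\mu_j}$. The condition $\lambda_0\notin\cH$ says that $\lambda_0$ does not take a negative integral value on any coroot of $\Sigma_0^+$. For such a weight, if $w\in W$ and $\lambda_0-w\lambda_0$ lies in the root lattice, then $\lambda_0-w\lambda_0$ is a nonnegative combination of simple roots \cite[\S\S3.4--3.5]{Hu08}. Therefore $\lambda_0+\mu\notin W\lambda_0$ for $\mu\neq0$.

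Let $k$ be as in Proposition~\ref{pro:Per}(c). Invariant polynomials separate $W$-orbits. So there is $D\in\DX$ with $\widehat D(-\lambda_0-\mu)\neq\widehat D(-\lambda_0)$ for all $\mu$ with $0<|\mu|\leq k$. Set
\[
q_\eps=\prod_{0<|\mu|\leq k}\frac{D-\widehat D(-\lambda-\mu)}{\widehat D(-\lambda)-\widehat D(-\lambda-\mu)} .
\]
Let $I^n=\sum_{|\mu|=n}z^\mu C^\infty$ be the space of functions near $\B$ that vanish to order $n$ on $\B$. We have $D^\lambda(z^\mu F)=z^\mu D^{\lambda+\mu}F$. By Lemma~\ref{lem:indicial}, $D^\lambda$ preserves $I^n$, and it acts on the image of $z^\mu C^\infty$ in $I^n/I^{n+1}$ by the scalar $\widehat D(-\lambda-\mu)$. Hence $q_\eps^\lambda$ maps $I^1$ into $I^{k+1}$.

After a cutoff, the amplitude of $u_\eps$ lies in $I^1$. Then $q_\eps u_\eps$ has an amplitude in $I_\Lambda$. The claim follows from Proposition~\ref{pro:Per}(b) and (c).
\end{proof}

Fix a continuous linear extension map $\phi\mapsto\tilde\phi$ from $C^\infty(\B)$ to $C^\infty(\tX)$, and put $\cT_\eps\phi=q_\eps S_\lambda\tilde\phi$. By the lemma, every holomorphic outgoing family $u_\eps$ with boundary values $\phi_\eps$ satisfies
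\begin{equation}\label{eq:T}
q_\eps\Per_\lambda u_\eps\equiv\cT_\eps\phi_\eps .
\end{equation}
Together with Proposition~\ref{pro:Per}(b), this gives
\begin{equation}\label{eq:Tinv}
\cT_\eps(\phi|_\lambda\gamma)\equiv\cT_\eps\phi\quad(\gamma\in\Gamma),\qquad\cT_\eps\phi\equiv0\quad\text{if $\phi$ vanishes near $\Lambda$}.
\end{equation}
For $u_\eps=R(\lambda^*)f_0$, Lemma~\ref{lem:outgoing}(b) shows that $q_\eps u_\eps-u_\eps$ vanishes near $\B$. So \eqref{eq:ext} and \eqref{eq:T} give
\begin{equation}\label{eq:RT}
R_\Gamma(\lambda^*)f\equiv\cT_\eps\phi_{f_0,\lambda}.
\end{equation}

\begin{lem}\label{lem:dense}
For every holomorphic outgoing family $u_\eps$, one has $\Res\big(q_\eps\Per_\lambda u_\eps\big)\in\cV(\lambda_0^*,\nu^*)$.
\end{lem}
\begin{proof}
Let $p\geq1$ bound the order of the pole of $\cT_\eps$. The map $\phi_\eps\mapsto\Res\cT_\eps\phi_\eps$ is continuous on $\mathcal J=C^\infty(\B)[\eps]/(\eps^p)$. Let $\mathcal J_0$ be the preimage of $\cV(\lambda_0^*,\nu^*)$. It is closed, because that space is finite dimensional. By \eqref{eq:T}, it suffices to prove that $\mathcal J_0=\mathcal J$.

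By \eqref{eq:RT}, $\mathcal J_0$ contains all $\eps^j\phi_{f_0,\lambda}$. Suppose that $\eps^{j+1}\mathcal J\subset\mathcal J_0$, which is true for $j=p-1$. Then $\eps^j\phi_{f_0,\lambda_0}\in\mathcal J_0$. By \eqref{eq:bv}, (F2) and the Hahn--Banach theorem, the functions $\phi_{f_0,\lambda_0}$ are dense in $C^\infty(\B)$. Hence $\eps^j\mathcal J\subset\mathcal J_0$. Descending induction on $j$ finishes the proof.
\end{proof}

\subsection{Poisson transforms as telescoping sums}
Fix a closed ball $C\subset\X$ around $o$. The set $Y=\Gamma C\cup\Lambda$ is compact by Lemma~\ref{lem:anosov}(a). Let $G$ act on $\tX\times\B\times\R$ by
\[
g(x,b,\tau)=(gx,\,gb,\,\tau+\rho\sigma(g,b)).
\]
By \eqref{eq:cocycle}, the function $\tau-\rho\beta(x,b)$, defined for $x\in\X$, is invariant. By \eqref{eq:beta}, it tends to $+\infty$ when $(x,b)$ tends to an antipodal pair and $\tau$ stays bounded. Set
\begin{align*}
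\Omega&=\{(x,b,\tau)\in Y\times\Lambda\times\R:\ x\neq b\},\\
\Omega_+&=\{(x,b,\tau)\in\Omega:\ x\in\Lambda\ \text{ or }\ \tau\geq\rho\beta(x,b)\}.
\end{align*}
The space $\Omega$ is locally compact, and $\Omega_+$ is closed in it. One may think of $\Omega_+$ as the space of pointed rays and lines from $x$ to $b$. Its part over $x\in\Lambda$ is the flow space used in \cite{Sa24}.

\begin{lem}\label{lem:proper}
$\Gamma$ acts properly on $\Omega$ and cocompactly on $\Omega_+$.
\end{lem}
\begin{proof}
Suppose that $(x_n,b_n,\tau_n)\to(x,b,\tau)$ and $\gamma_n(x_n,b_n,\tau_n)\to(x',b',\tau')$ in $\Omega$, with distinct $\gamma_n$. We may assume that $\gamma_n^{\pm1}o\to b^\pm\in\Lambda$. If $b\neq b^-$, Lemma~\ref{lem:contract} gives $\rho\sigma(\gamma_n,b_n)\to\infty$, which is impossible. So $b=b^-$, and by symmetry $b'=b^+$. But then $x\neq b^-$, and Lemma~\ref{lem:contract} gives $x'=b^+=b'$. This contradiction proves properness.

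The closure $E$ of $\{(\gamma x,b):x\in C,\ (\gamma,b)\in\mathcal E\}$ is a compact subset of $Y\times\Lambda$ which misses the diagonal. Let $(x,b,\tau)\in\Omega_+$ with $x\in C$, and let $(\gamma_n)$ be a geodesic ray from $e$ to $b$. Then $\gamma_n^{-1}(x,b,\tau)\in E\times\{\tau_n\}$, where $\tau_n=\tau-\rho\sigma(\gamma_n,\gamma_n^{-1}b)$. There is a constant $c$, depending only on $C$ and on the generators, such that $\tau_0\geq-c$ and $|\tau_{n+1}-\tau_n|\leq c$. By Lemma~\ref{lem:anosov}(b), $\tau_n\to-\infty$. Hence $|\tau_n|\leq c$ for some $n$.

Thus $\Gamma(E\times[-c,c])$ contains every point of $\Omega_+$ with $x\in\X$. These points are dense in $\Omega_+$. By properness $\Gamma(E\times[-c,c])$ is closed in $\Omega$, so it contains $\Omega_+$.
\end{proof}

\begin{pro}\label{pro:telescope}
Let $\lambda\in\fa_\C^*$ and $T\in\cC_\lambda$. There are a finite set $\Gamma_0\subset\Gamma$ and $\lambda^*$-outgoing functions $J_s$, $s\in\Gamma_0$, such that
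\[
w=\sum_{s\in\Gamma_0}(J_s\circ s^{-1}-J_s)
\]
vanishes near $\Lambda$ and satisfies $\sum_{\gamma\in\Gamma}w\circ\gamma=\cP_\lambda T$ on $C$.
\end{pro}
\begin{proof}
By a \emph{germ} along a subset of a manifold we mean a section, over that subset, of the sheaf of smooth functions of the manifold. Its support is the set of points of the subset where its stalk is nonzero. A compactly supported germ along $Y\times\Lambda\times\R$ is represented by a function in $C_c^\infty(\tX\times\B\times\R)$. Integration in $\tau$ then gives a well defined germ along $Y\times\Lambda$. This operation commutes with $\Gamma$. So does $\partial_\tau$, which we denote by a prime.

Let $\zeta_0\in C^\infty(\R)$ equal $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $\zeta=\zeta_0(\tau-\rho\beta(x,b))$ near the points of $\Omega$ with $x\in\X$, and $\zeta=1$ near those with $x\in\Lambda$. By \eqref{eq:beta} these definitions are compatible. So $\zeta$ is an invariant germ along $\Omega$, supported in $\Omega_+$. The support of $\zeta'$ contains no point with $x\in\Lambda$.

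By Lemma~\ref{lem:proper}, there is a nonnegative $\theta\in C_c^\infty(\tX\times\B\times\R)$, vanishing near $\{x=b\}$, such that every orbit in $\Omega_+$ meets $\{\theta>0\}$. By properness, $\bar\theta=\sum_\gamma\theta\circ\gamma$ is a locally finite sum of germs along $\Omega$. It is positive on an invariant open neighborhood of $\Omega_+$ in $\Omega$. Along this neighborhood, $\chi=\theta/\bar\theta$ satisfies
\begin{equation}\label{eq:partition}
\sum_\gamma\chi\circ\gamma=1,\qquad\sum_\gamma\chi'\circ\gamma=0 .
\end{equation}
Let $\Gamma_0$ be the finite symmetric set of $s\in\Gamma$ such that the compact set $\Omega\cap\supp\theta$ meets its translate by $s$. The germs $\zeta\chi$ and $\zeta\chi'\cdot(\chi\circ s)$ have compact support in $\Omega_+$, so they extend by zero to $Y\times\Lambda\times\R$. Define
\[
m_s=\int_\R\zeta\,\chi'\cdot(\chi\circ s)\,d\tau,\qquad m=\sum_{s\in\Gamma_0}(m_s\circ s^{-1}-m_s).
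\]
We have $m_s\circ s^{-1}=\int\zeta\chi\cdot(\chi'\circ s^{-1})\,d\tau$. By \eqref{eq:partition} and an integration by parts,
\[
m=-\int_\R\zeta\chi'\,d\tau=\int_\R\zeta'\chi\,d\tau .
\]
Consequently the support of $m$ is a compact subset of $\Gamma C\times\Lambda$, and
\begin{equation}\label{eq:mass}
\sum_{\gamma\in\Gamma}m\circ\gamma=\int_\R\zeta'\,d\tau=1\quad\text{along }C\times\Lambda .
\end{equation}
Only finitely many terms of this sum are nonzero.

The support of $m_s$ is compact and contains no non-antipodal pair of $\B\times\B$. We may therefore represent $m_s$ by a function in $C^\infty(\tX\times\B)$ which vanishes near all such pairs. Set
\[
J_s(x)=T\big(m_s(x,\cdot)\,p_\lambda(x)\big)\qquad(x\in\X).
\]
By \eqref{eq:beta}, the function $e^{(\lambda^*+\rho)\kappa(x)}m_s(x,b)p_\lambda(x)(b)$ extends smoothly to a neighborhood of $\B\times\B$. So $J_s$ is $\lambda^*$-outgoing. Since $T$ is conformal and $p_\lambda(\gamma x)|_\lambda\gamma=p_\lambda(x)$, we have $J_s(\gamma x)=T\big((m_s\circ\gamma)(x,\cdot)\,p_\lambda(x)\big)$. Hence
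\[
w(\gamma x)=T\big((m\circ\gamma)(x,\cdot)\,p_\lambda(x)\big)\qquad(\gamma\in\Gamma,\ x\in\X).
\]
Now $T$ is supported in $\Lambda$, and $m$ vanishes near $\Lambda\times\Lambda$. So $w$ vanishes near $\Lambda$. For $x\in C$, \eqref{eq:mass} gives $\sum_\gamma w(\gamma x)=T(p_\lambda(x))$.
\end{proof}

\subsection{The quantum-classical correspondence}

\begin{thm}\label{thm:qc}
Let $\lambda_0\notin\cH$ and $\nu\in\fa_+^*$.

\textup{(a)} The following are equivalent: $\lambda_0$ is a resonance; $\cV(\lambda_0,\nu)\neq0$; $\cC_{\lambda_0}\neq0$.

\textup{(b)} The Poisson transform $\cP_{\lambda_0}$ maps $\cC_{\lambda_0}$ injectively into $\cV(\lambda_0,\nu)$.

\textup{(c)} If $\inner{\lambda_0}{\nu}\neq0$, then $\cP_{\lambda_0}(\cC_{\lambda_0})$ is exactly the space of joint eigenfunctions of $\DX$ in $\cV(\lambda_0,\nu)$.

\textup{(d)} If $R_\Gamma(\lambda_0+\eps\nu)$ has a simple pole at $\eps=0$, then the range of its residue operator is $\cP_{\lambda_0}(\cC_{\lambda_0})$.
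\end{thm}
\begin{proof}
We keep the notation of \S\ref{ss:bv}.

(b) Injectivity is (F2). Since $\cH$ and $\fa_+^*$ are stable under $*$, it suffices to show that $u=\cP_{\lambda_0^*}T$ lies in $\cV(\lambda_0^*,\nu^*)$ for every $T\in\cC_{\lambda_0^*}$. Choose a ball $C$, and let $J_s$ and $w$ be given by Proposition~\ref{pro:telescope}. The $J_s$ are $\lambda_0$-outgoing. Put
\[
J_{s,\eps}=e^{-\eps\nu\tilde\kappa}J_s,\qquad w_\eps=\sum_{s\in\Gamma_0}(J_{s,\eps}\circ s^{-1}-J_{s,\eps}).
\]
Then $\Per_\lambda w_\eps=0$ by Proposition~\ref{pro:Per}(b). The function $w$ vanishes near $\Lambda$, so it is outgoing for every parameter, and $\Per_\lambda w=\sum_\gamma w\circ\gamma$. Moreover $w_\eps=w$ at $\eps=0$. By the division property, $u_\eps=(w-w_\eps)/\eps$ is a holomorphic outgoing family, and
\[
\Per_\lambda u_\eps=\frac1\eps\sum_{\gamma\in\Gamma}w\circ\gamma .
\]
Lemma~\ref{lem:dense} shows that $q_0\sum_\gamma w\circ\gamma$ lies in $\cV(\lambda_0^*,\nu^*)$. On the interior of $C$ this function equals $q_0u=\widehat q_0(\lambda_0^*)u=u$. If $C$ is large, restriction to its interior is injective on the finite dimensional space $\cV(\lambda_0^*,\nu^*)+\C u$. Hence $u\in\cV(\lambda_0^*,\nu^*)$.

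(c) and (d) For $g\in C_c^\infty(\GX)$, define a meromorphic family of distributions on $\B$ by $T_{g,\eps}(\phi)=\mathbf c(\lambda)^{-1}\inner g{\cT_\eps\phi}$. The symmetry in \eqref{eq:RGamma} persists under continuation. Together with \eqref{eq:RT} and \eqref{eq:bv}, it gives $\inner f{R_\Gamma(\lambda)g}\equiv\int_\X f_0\,\cP_\lambda T_{g,\eps}\,dx$ for all $f_0$. That is,
\begin{equation}\label{eq:RP}
R_\Gamma(\lambda)g\equiv\cP_\lambda T_{g,\eps}.
\end{equation}
So every $u\in\cV(\lambda_0,\nu)$ has the form $u=\Res\cP_\lambda T_\eps$, where $T_\eps=\sum_j\eps^jT_{g_j,\eps}$ is a finite sum.

Suppose $u\neq0$. Then $T_\eps$ has a pole, say of order $p\geq1$ with leading coefficient $T\neq0$. By \eqref{eq:Tinv}, $T\in\cC_{\lambda_0}$. Since $\widehat\Delta(\lambda)-\widehat\Delta(\lambda_0)=-2\eps\inner{\lambda_0}\nu+O(\eps^2)$, we obtain
\[
(\Delta-\widehat\Delta(\lambda_0))^{p}u=0,\qquad
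(\Delta-\widehat\Delta(\lambda_0))^{p-1}u=(-2\inner{\lambda_0}\nu)^{p-1}\,\cP_{\lambda_0}T .
\]
By (F2), $\cP_{\lambda_0}T\neq0$. If $\inner{\lambda_0}\nu\neq0$ and $u$ is an eigenfunction of $\Delta$, it follows that $p=1$ and $u=\cP_{\lambda_0}T$. With (b), this proves (c). By (F2) and \eqref{eq:RP}, the families $T_{g,\eps}$ and $R_\Gamma(\lambda)g$ have poles of the same order. With (b), this proves (d).

(a) We have just seen that $\cV(\lambda_0,\nu)\neq0$ implies $\cC_{\lambda_0}\neq0$. The converse follows from (b). Clearly $\cV(\lambda_0,\nu)\neq0$ implies that $\lambda_0$ is a resonance. It remains to show that $R_\Gamma$ is holomorphic near $\lambda_0$ when $\cC_{\lambda_0}=0$.

We first claim that the set of $\lambda'$ with $\cC_{\lambda'}\neq0$ is closed. Let $0\neq T_n\in\cC_{\lambda_n}$ with $\lambda_n\to\lambda_\infty$, and view $T_n$ as a distribution on $\tX$. Then $T_n\cL_{\lambda_n}=T_n$. In the notation of Proposition~\ref{pro:fredholm}, applied at $\lambda_\infty$, this gives
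\[
T_n=\sum_iT_n(\psi_i)\,\ell_i\cG_{\lambda_n}.
\]
Normalize the vectors $(T_n(\psi_i))_i$ to have length one. Then a subsequence of $T_n$ converges in $C^k(\tX)'$ to a nonzero limit, and this limit lies in $\cC_{\lambda_\infty}$. The claim follows.

Now let $\cC_{\lambda_0}=0$. By the claim, $\cV(\lambda',\nu)=0$ for all $\lambda'$ near $\lambda_0$. So near $\lambda_0$ the restrictions of $R_\Gamma$ to the lines of direction $\nu$ have no poles. Choose a small circle $|\eps|=c$ on which $\lambda_0+\eps\nu\notin Z^*$. Then
\[
\frac1{2\pi i}\oint_{|\eps|=c}R_\Gamma(\lambda'+\eps\nu)\,\frac{d\eps}\eps
\]
is holomorphic for $\lambda'$ near $\lambda_0$, and it equals $R_\Gamma(\lambda')$ outside $Z^*$.
\end{proof}

\begin{rem}
The condition $\inner{\lambda_0}\nu\neq0$ holds for generic $\nu$ unless $\lambda_0=0$. The pullback along $G/M\to G/P$, as in \cite{HWW23}, turns $\cC_\lambda$ into a space of distributions on $\Gamma\backslash G/M$. They are $N$-invariant eigendistributions of the Weyl chamber flow, supported on the chambers that end in $\Lambda$. In this sense Theorem~\ref{thm:qc} extends the first band correspondences of \cite{GHW18,HWW23} to quotients of infinite volume and arbitrary rank.
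\end{rem}

\section{Location and counting of the resonances}

\subsection{The leading resonances}

\begin{thm}\label{thm:location}
No resonance has its real part in $\cD$. Every $\eta\in\partial\cD\setminus\cH$ is a resonance, and $\cV(\eta,\nu)$ contains a positive joint eigenfunction for every $\nu\in\fa_+^*$.
\end{thm}
\begin{proof}
If $\Re\lambda_0\in\cD$, the series $S_\lambda$ converges near $\lambda_0^*$. Then $\cV(\lambda_0,\nu)=0$, and Theorem~\ref{thm:qc}(a) applies.

Let $\eta\in\partial\cD$. There is $c>0$ with $\rho(H)\geq c|H|$ on $\overline{\fa^+}$. Hence the Dirichlet series $\eps\mapsto S_{\eta+\eps\rho}1(o)$ has abscissa of convergence $0$. Its coefficients are positive, so by Landau's theorem it is singular at $\eps=0$. The singularity is a pole, of some order $p$. We now argue as in Patterson's construction. Since $|S_{\eta+\eps\rho}F|\leq|F|_0\,S_{\eta+\eps\rho}1$ for $\eps>0$, the limit
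\[
T(F)=\lim_{\eps\downarrow0}\eps^pS_{\eta+\eps\rho}F(o)\qquad(F\in C^\infty(\tX))
\]
exists and defines a nonzero positive measure. By Proposition~\ref{pro:Per}(b) and (c), it lies in $\cC_\eta$. Now apply Theorem~\ref{thm:qc}.
\end{proof}

\begin{rem}
The set $\rho+\partial\cD$ is the critical hypersurface of $\Gamma$. Suppose that $G$ is algebraic, $r\geq2$ and $\Gamma$ is Zariski dense. Then this hypersurface bounds a strictly convex set \cite[Theorem A]{Sa24}. So a dense open subset of $\partial\cD$ lies outside $\cH$ and consists of resonances. The corresponding statement for the resonances of the flow is in \cite{GLW26}.
\end{rem}

\subsection{A fractal Weyl upper bound}
Let $N_\Lambda(h)$ be the least number of Riemannian balls of radius $h$ needed to cover $\Lambda$. Let $\mathrm{vol}$ denote the $(2r-2)$-dimensional Hausdorff measure on $\fa_\C^*$. For $r=1$ it is the counting measure. The integral below is understood as an upper integral.

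\begin{thm}\label{thm:weyl}
For every $L>0$ there is $C>0$ such that, for all $\xi\in\fa^*$,
\[
\int_{\mathcal R_\Gamma\cap\{|\lambda-i\xi|\leq L\}}\mult(\lambda)\,d\mathrm{vol}(\lambda)\leq C\,N_\Lambda\Big(\frac1{1+|\xi|}\Big).
\]
\end{thm}
\begin{proof}
Fix $\eta\in\fa^*$ with $\Theta(\eta)\leq\frac12$. Put $h=(1+|\xi|)^{-1}$ and $\lambda_1=\eta+i\xi$. Let $\mathbb B$ be the open ball of radius $3(L+|\eta|)$ around $\lambda_1$. Choose $k\geq1$ with $2^{-k}\Theta\leq\frac12$ on $\mathbb B$. This choice, and all constants below, are independent of $\xi$.

\emph{Step 1: iteration.} Put $n_j(F)=h^j|F|_j$, and give $C^k(\tX)$ the norm $\|F\|=\sum_{j\leq k}n_j(F)$. For $\lambda\in\mathbb B$, \eqref{eq:LY} reads
\[
n_j(\cL_\lambda F)\leq2^{-j}\Theta(\lambda)\,n_j(F)+C\sum_{l<j}n_l(F).
\]
This system is triangular. Its last diagonal entry is at most $\frac12$, and at $\lambda_1$ all diagonal entries are at most $\frac12$. Iterating it gives, for $m\geq1$,
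\begin{equation}\label{eq:iterate}
\|\cL_\lambda^mF\|\leq2^{-m}n_k(F)+C_m\sum_{l<k}n_l(F),\qquad\|\cL_{\lambda_1}^m\|\leq Cm^k2^{-m}.
\end{equation}

\emph{Step 2: approximation of finite rank.} Let $\vartheta>0$ be small. Take a partition of unity $(\omega_i)$ on $\tX$, subordinate to balls of radius $\vartheta h$ with uniformly bounded overlap, such that $|\omega_i|_j\leq C_j(\vartheta h)^{-j}$. Choose $y_i\in\supp\omega_i$, taking $y_i\in\Lambda$ whenever possible. Let $F_i$ be the Taylor polynomial of $F$ of degree $k-1$ at $y_i$, in normal coordinates, and put $QF=\sum_i\omega_iF_i$. Taylor's formula and Leibniz's rule give
\begin{equation}\label{eq:Q}
n_j(F-QF)\leq C\vartheta^{k-j}\|F\|\qquad(0\leq j\leq k),
\end{equation}
with $C$ independent of $\vartheta$. In particular $\|Q\|$ is bounded independently of $\vartheta$. By \eqref{eq:iterate} and \eqref{eq:Q}, we can fix first $m$ and then $\vartheta$ so that $A_\lambda=\cL_\lambda^m(1-Q)$ satisfies
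\[
\|A_\lambda\|\leq\tfrac12\quad(\lambda\in\mathbb B),\qquad\|Q\|\,\|\cL_{\lambda_1}^m\|\leq\tfrac14 .
\]
Both $\cL_\lambda$ and $Q$ preserve the closed subspace $I_\Lambda$. So they act on $E=C^k(\tX)/I_\Lambda$ with the same bounds. Only the $\omega_i$ whose support meets $\Lambda$ contribute to $E_0=QE$. Hence $\dim E_0\leq CN_\Lambda(h)$.

\emph{Step 3: a determinant.} For $\lambda\in\mathbb B$ put
\[
B_\lambda=Q(1-A_\lambda)^{-1}\cL_\lambda^m\big|_{E_0},\qquad d(\lambda)=\det(1-B_\lambda).
\]
Then $d$ is holomorphic, $\|B_\lambda\|\leq C$ and $\|B_{\lambda_1}\|\leq\frac12$. Therefore
\begin{equation}\label{eq:det}
\sup_{\mathbb B}\log|d|-\log|d(\lambda_1)|\leq CN_\Lambda(h).
\end{equation}

We claim that $\mult(\lambda_0)\leq\ord_{\lambda_0}d$ for $\lambda_0\in\mathcal R_\Gamma\cap\mathbb B$. Choose $\nu\in\fa_+^*$ such that $d(\lambda_0+\eps\nu)$ vanishes at $\eps=0$ exactly to order $\ord_{\lambda_0}d$, and write $\lambda=\lambda_0+\eps\nu$. Consider an element $u=\Res\sum_j\eps^jR_\Gamma(\lambda)g_j$ of $\cV(\lambda_0,\nu)$. Let $\ell$ be the polar part of the functional $\sum_j\eps^j\inner{g_j}{S_\lambda\,\cdot\,}$. By \eqref{eq:RGamma}, \eqref{eq:Per} and \eqref{eq:ext},
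\[
\inner fu=\Res\ell(F_{f_0,\lambda}),
\]
where $F_{f_0,\lambda}$ is the amplitude of $R(\lambda^*)f_0$. So $\ell$ determines $u$ linearly.

By Proposition~\ref{pro:Per}(c), the coefficients of $\ell$ lie in $E'$. By \eqref{eq:renewal}, $\ell\cL_\lambda^m\equiv\ell$. It follows that $\ell(1-A_\lambda)\equiv\ell Q$, and hence
\[
\ell\equiv\ell Q(1-A_\lambda)^{-1},\qquad\ell\equiv\ell Q(1-A_\lambda)^{-1}\cL_\lambda^m .
\]
The first relation shows that $\ell$ is determined by its restriction $\ell_0$ to $E_0$. The second shows that $\ell_0(1-B_\lambda)\equiv0$. By the Smith normal form over the ring of convergent power series in $\eps$, the polar parts $\ell_0$ with this property form a space of dimension $\ord_{\eps=0}d(\lambda_0+\eps\nu)$. This proves the claim.

\emph{Step 4: Jensen's formula.} By the Poincar\'e--Lelong formula, the Riesz measure of the subharmonic function $\log|d|$ is a constant multiple of $(\ord d)\,\mathrm{vol}$. Jensen's formula bounds its mass in the ball $|\lambda-\lambda_1|\leq L+|\eta|$ by a constant times the left-hand side of \eqref{eq:det}. This ball contains $\{|\lambda-i\xi|\leq L\}$.
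\end{proof}

\begin{rem}
For a convex cocompact quotient of a real hyperbolic space, $N_\Lambda(h)$ is comparable to $h^{-\dim\Lambda}$. In that case Theorem~\ref{thm:weyl} gives the exponent of \cite{GLZ04,DD13}.
\end{rem}

\begin{thebibliography}{GGKW17}

\bibitem[BPS19]{BPS19} J.~Bochi, R.~Potrie and A.~Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[BO00]{BO00} U.~Bunke and M.~Olbrich, The spectrum of Kleinian manifolds, \emph{J. Funct. Anal.} 172 (2000).

\bibitem[BO12]{BO12} U.~Bunke and M.~Olbrich, Towards the trace formula for convex-cocompact groups, in \emph{Contributions in Analytic and Algebraic Number Theory}, Springer, 2012.

\bibitem[DD13]{DD13} K.~Datchev and S.~Dyatlov, Fractal Weyl laws for asymptotically hyperbolic manifolds, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem[DH24]{DH24} B.~Delarue and J.~Hilgert, Quantum resonances and scattering poles of classical rank one locally symmetric spaces, arXiv:2403.14426.

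\bibitem[EMM91]{EMM91} C.~Epstein, R.~Melrose and G.~Mendoza, Resolvent of the Laplacian on strictly pseudoconvex domains, \emph{Acta Math.} 167 (1991).

\bibitem[GLW26]{GLW26} Y.~Guedes Bonthonneau, T.~Lefeuvre and T.~Weich, The spectrum of Anosov representations, arXiv:2603.24519.

\bibitem[GGKW17]{GGKW17} F.~Gu\'eritaud, O.~Guichard, F.~Kassel and A.~Wienhard, Anosov representations and proper actions, \emph{Geom. Topol.} 21 (2017).

\bibitem[GHW18]{GHW18} C.~Guillarmou, J.~Hilgert and T.~Weich, Classical and quantum resonances for hyperbolic surfaces, \emph{Math. Ann.} 370 (2018).

\bibitem[GLZ04]{GLZ04} L.~Guillop\'e, K.~Lin and M.~Zworski, The Selberg zeta function for convex co-compact Schottky groups, \emph{Comm. Math. Phys.} 245 (2004).

\bibitem[GZ95]{GZ95} L.~Guillop\'e and M.~Zworski, Polynomial bounds on the number of resonances for some complete spaces of constant negative curvature near infinity, \emph{Asymptotic Anal.} 11 (1995).

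\bibitem[HS94]{HS94} G.~Heckman and H.~Schlichtkrull, \emph{Harmonic Analysis and Special Functions on Symmetric Spaces}, Academic Press, 1994.

\bibitem[He2]{He2} S.~Helgason, \emph{Groups and Geometric Analysis}, Amer. Math. Soc., 2000.

\bibitem[He3]{He3} S.~Helgason, \emph{Geometric Analysis on Symmetric Spaces}, 2nd ed., Amer. Math. Soc., 2008.

\bibitem[Hi23]{Hi23} J.~Hilgert, Quantum-classical correspondences for locally symmetric spaces, arXiv:2303.00578.

\bibitem[HP09]{HP09} J.~Hilgert and A.~Pasquale, Resonances and residue operators for symmetric spaces of rank one, \emph{J. Math. Pures Appl.} 91 (2009).

\bibitem[HPP14]{HPP14} J.~Hilgert, A.~Pasquale and T.~Przebinda, Resonances for the Laplacian on Riemannian symmetric spaces: the case of $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$, arXiv:1411.6527.

\bibitem[HPP15a]{HPP15a} J.~Hilgert, A.~Pasquale and T.~Przebinda, Resonances for the Laplacian on products of two rank one Riemannian symmetric spaces, arXiv:1508.07032.

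\bibitem[HPP15b]{HPP15b} J.~Hilgert, A.~Pasquale and T.~Przebinda, Resonances for the Laplacian: the cases $BC_2$ and $C_2$ (except $\mathrm{SO}_0(p,2)$ with $p>2$ odd), arXiv:1511.00488.

\bibitem[HWW23]{HWW23} J.~Hilgert, T.~Weich and L.~Wolf, Higher rank quantum-classical correspondence, \emph{Anal. PDE} 16 (2023).

\bibitem[H\"o]{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[Hu08]{Hu08} J.~Humphreys, \emph{Representations of Semisimple Lie Algebras in the BGG Category $\mathcal O$}, Amer. Math. Soc., 2008.

\bibitem[KLP17]{KLP17} M.~Kapovich, B.~Leeb and J.~Porti, Anosov subgroups: dynamical and geometric characterizations, \emph{Eur. J. Math.} 3 (2017).

\bibitem[KLP18]{KLP18} M.~Kapovich, B.~Leeb and J.~Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, \emph{Geom. Topol.} 22 (2018).

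\bibitem[KO77]{KO77} M.~Kashiwara and T.~Oshima, Systems of differential equations with regular singularities and their boundary value problems, \emph{Ann. of Math.} 106 (1977).

\bibitem[MM87]{MM87} R.~Mazzeo and R.~Melrose, Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature, \emph{J. Funct. Anal.} 75 (1987).

\bibitem[MV05]{MV05} R.~Mazzeo and A.~Vasy, Analytic continuation of the resolvent of the Laplacian on symmetric spaces of noncompact type, \emph{J. Funct. Anal.} 228 (2005).

\bibitem[MW92]{MW92} R.~Miatello and N.~Wallach, The resolvent of the Laplacian on locally symmetric spaces, \emph{J. Differential Geom.} 36 (1992).

\bibitem[Op95]{Op95} E.~Opdam, Harmonic analysis for certain representations of graded Hecke algebras, \emph{Acta Math.} 175 (1995).

\bibitem[Os78]{Os78} T.~Oshima, A realization of Riemannian symmetric spaces, \emph{J. Math. Soc. Japan} 30 (1978).

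\bibitem[Ru90]{Ru90} D.~Ruelle, An extension of the theory of Fredholm determinants, \emph{Publ. Math. IH\'ES} 72 (1990).

\bibitem[Sa24]{Sa24} A.~Sambarino, A report on an ergodic dichotomy, \emph{Ergodic Theory Dynam. Systems} 44 (2024).

\bibitem[Str05]{Str05} A.~Strohmaier, Analytic continuation of resolvent kernels on noncompact symmetric spaces, \emph{Math. Z.} 250 (2005).

\bibitem[Su85]{Su85} D.~Sullivan, Quasiconformal homeomorphisms and dynamics II, \emph{Acta Math.} 155 (1985).

\end{thebibliography}

\end{document}
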